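\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{con}[theo]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbb M}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bC}{\mathbf C}
\newcommand{\bS}{\mathbf S}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Dislocations in anharmonic crystals]{Coulomb's law and the Peach--Koehler force\\ for dislocations in anharmonic crystals\\ at positive temperature}
\author{Claude}
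\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of two-dimensional melting rests on the premise that dislocations in a thermally vibrating crystal interact logarithmically, with a strength given by the elastic constants of the crystal at the temperature in question. We prove this for all uniformly stable anharmonic lattice models with a finite range interaction whose Hessian is bounded and H\"older continuous. The displacements may have any number of components, and neither the temperature nor the anharmonicity needs to be small. We show that the correlation of a neutral system of dislocations is asymptotic to a product of core constants times the Boltzmann factor of the continuum elastic energy. We also show that the change in free energy when one dislocation makes a single lattice step is given by the Peach--Koehler force. Both results come with power-saving error terms.
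\end{abstract}

\maketitle

\section{Introduction}

Take a large two-dimensional crystal in thermal equilibrium, and create in it finitely many dislocations\footnote{A dislocation is a face of the lattice around which the displacement of the atoms is multivalued. The increment picked up along a circuit around the face is its \emph{Burgers vector}. Screw dislocations correspond to scalar displacements, and edge dislocations to displacements in the plane.}. We hold the dislocations in place and let all the atoms vibrate. The \emph{correlation} of the dislocations is the partition function of this system divided by that of the perfect crystal. Minus its logarithm is the free energy needed to create them.

One would like to know the following.

\medskip
(1) How does this free energy depend on the positions of the dislocations, when they are far apart?

\smallskip
(2) By how much does it change when one dislocation moves by one lattice step?

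\medskip
The expected answers are classical. For (1) it is a sum of core energies, plus the logarithmic interaction given by linear elasticity. For (2) it is the gradient of that interaction, which up to sign is the force of Peach and Koehler \cite{PK}. The elastic constants in these formulas should be the \emph{isothermal} ones, that is, the second derivatives of the bulk free energy with respect to strain. This is the starting point of the melting theory of Kosterlitz and Thouless \cite{KT}, Nelson and Halperin \cite{NH} and Young \cite{Y}.

For harmonic crystals, such as the model of Ariza and Ortiz \cite{AO}, the vibrations decouple exactly from the dislocations, and both questions become questions about a lattice Green function. The positive temperature theory of Giuliani and Theil \cite{GT} is built on this decoupling.

For nonlinear lattice models at zero temperature, the interaction of screw dislocations was analyzed by Alicandro, De Luca, Garroni and Ponsiglione \cite{ADGP} and by Hudson and Ortner \cite{HO}, and the far field of a dislocation by Ehrlacher, Ortner and Shapeev \cite{EOS}. At positive temperature, defect free energies have been treated for chains by Dobson, Duong and Ortner \cite{DDO}, through low temperature expansions by Shapeev and Luskin \cite{SL}, and for point defects in the harmonic approximation by Braun, Duong and Ortner \cite{BDO}.

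For exactly solvable models more is known. A monomer in a planar bipartite dimer system is a screw dislocation of the height function. In that setting question (1) goes back to Fisher and Stephenson \cite{FiSt}, and Coulomb laws were proved by Ciucu \cite{Cec} and Dub\'edat \cite{Dub}. Question (2) was answered for a family of holes in lozenge tilings by Ciucu \cite{Cdis}. These results depend on determinant formulas. As far as we know, the literature contains no answer to either question for an anharmonic elastic lattice at a fixed positive temperature.

In this paper we answer both questions for all models satisfying the regularity and stability hypotheses (A1) and (A2) of Section 2. Theorem \ref{tA} answers (1), including the constant term, and Theorem \ref{tB} answers (2). The models include the uniformly convex Ginzburg--Landau interface with H\"older continuous second derivative, and the triangular Ariza--Ortiz crystal with anharmonic springs. They do not include non-convex energies, and the dislocations are prescribed rather than thermally created. One consequence is that the criterion for a dislocation pair to be bound holds with the isothermal constants. We explain this in Section 9.

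The difficulty is that thermal strains are of order one everywhere, so the energy cannot be linearized, however far one goes from the dislocations. We linearize the free energy instead. The strain of a dislocation decays like $1/|x|$, so it lies in $\ell^p$ for each $p>2$, but not in $\ell^2$. We show that the free energy minus its Taylor polynomial of degree two is continuous on $\ell^p$ for some $p>2$. The logarithm can then only come from the quadratic term, which we identify by testing it on long waves. The rest splits into core energies.

Gradient models with convex interaction have a large literature, mostly on the scalar case. We use the coupling of Langevin dynamics due to Funaki and Spohn \cite{FuSp}, and the representation of covariances through a linear equation due to Helffer and Sj\"ostrand \cite{HS}, Naddaf and Spencer \cite{NS} and Giacomin, Olla and Spohn \cite{GOS}. Covariance decay was obtained by Delmotte and Deuschel \cite{DD}, and exponential moments of the field were studied by Conlon and Spencer \cite{CS} by means of singular integrals. Armstrong and Wu \cite{AW} and Armstrong and Dario \cite{AD} proved that the scalar surface tension is twice differentiable, and that its Hessian governs the fluctuations. Our Section 5 is an instance of the principle, explained in \cite{AFK,AD}, that homogenization commutes with linearization. The maximum principle and the De Giorgi--Nash theory are not available for vector displacements. In their place we use Meyers' estimate \cite{Mey} and the compactness method of Avellaneda and Lin \cite{AL}.

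\section{Definitions and statement of results}

Fix $m\ge1$, and let $\M$ be the space of real $m\times2$ matrices, with the entrywise dot product. A \emph{displacement} is a function $u:\Z^2\to\R^m$. A \emph{strain} is a function $\eta:\Z^2\to\M$; its columns are denoted by $\eta_1,\eta_2$. Let $\nabla u$ be the strain with columns $\nabla_ju(x)=u(x+e_j)-u(x)$, let $\nabla^*$ be the adjoint of $\nabla$ for the $\ell^2$ inner product $\langle\cdot,\cdot\rangle$, and set
\[
\curl\eta=\nabla_1\eta_2-\nabla_2\eta_1,\qquad (k_1,k_2)^\perp=(-k_2,k_1).
\]

Given a finite set $\Gamma\subset\Z^2$ and a function $V:\M^\Gamma\to\R$, the energy\footnote{The inverse temperature is included in $V$. The hypotheses below are preserved when $V$ is multiplied by a positive constant, so our results hold at all temperatures.} of a strain is
\[
H(\eta)=\sum_xV\big((\eta(x+y))_{y\in\Gamma}\big).
\]
On $\Z^2$ this sum is formal, but the stress $\sigma(\eta)(x)=\partial H/\partial\eta(x)$ is well defined, and so is the operator $A(\eta)$ with kernel $\partial^2H/\partial\eta(x)\partial\eta(y)$. We make two assumptions.

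\medskip
(A1) $V$ is of class $C^2$, and $D^2V$ is bounded and H\"older continuous of some exponent $\kappa\in(0,1]$.

\smallskip
(A2) There is $\lambda>0$ such that $\langle\nabla v,A(\eta)\nabla v\rangle\ge\lambda\langle\nabla v,\nabla v\rangle$ for all strains $\eta$ and all finitely supported displacements $v$.

\medskip
For example, let $\phi:\R\to\R$ have a H\"older continuous second derivative lying between two positive constants. For $m=1$ one can take $V=\phi(\eta_1)+\phi(\eta_2)$. For $m=2$ one can take the triangular crystal
\[
V=\phi(d_1\cdot\eta_1)+\phi(d_2\cdot\eta_2)+\phi\big((d_2-d_1)\cdot(\eta_2-\eta_1)\big),
\]
where $d_1,d_2$ are unit vectors at an angle of $60^\circ$. The latter is invariant under infinitesimal rotations, so it is not strictly convex, but it satisfies (A2)\footnote{Use Plancherel's identity. Among $|e^{ik_1}-1|$, $|e^{ik_2}-1|$ and $|e^{ik_2}-e^{ik_1}|$, the second largest is at least half the largest, and any two of the three bond directions are linearly independent.}.

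Let $\T_N=(\Z/N\Z)^2$, with $N$ large. For a strain $\be$ on $\T_N$ set
\[
Z_N(\be)=\int e^{-H(\be+\nabla u)}\,du,\qquad F_N(\be)=-\log\frac{Z_N(\be)}{Z_N(0)},
\]
the integral being over the displacements on $\T_N$ with sum zero. Note that $F_N(\be+\nabla v)=F_N(\be)$. Regarding $P\in\M$ as a constant strain, define the bulk free energy by
\begin{equation}\label{ef}
f(P)=\lim_{N\to\infty}f_N(P),\qquad f_N(P)=N^{-2}F_N(P).
\end{equation}

Let $x_1,\dotsc,x_n\in\Z^2$ be distinct, and let $b_1,\dotsc,b_n\in\R^m$ have sum zero. Choose a finitely supported strain $\be$ with
\begin{equation}\label{ecurl}
\curl\be=b_1\delta_{x_1}+\dots+b_n\delta_{x_n},
\end{equation}
for instance one carried by cuts joining the $x_i$'s. The \emph{correlation} of the dislocations with positions $x_i$ and Burgers vectors $b_i$ is
\begin{equation}\label{eom}
\omega(x_1,\dotsc,x_n)=\lim_{N\to\infty}\frac{Z_N(\be)}{Z_N(0)}.
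\end{equation}
Two choices of $\be$ differ by the gradient of a finitely supported displacement, so they give the same $\omega$.

We show in Proposition \ref{tlim} that the limits \eqref{ef} and \eqref{eom} exist, that $f$ is of class $C^2$, and that
\begin{equation}\label{eLH}
(z\otimes k)\cdot\bC(z\otimes k)\ge\lambda|z|^2|k|^2,\qquad z\in\R^m,\ k\in\R^2,
\end{equation}
where $\bC=D^2f(0)$ is the tensor of isothermal elastic constants. Let $\bS=Df(0)$ be the ambient stress.

For $k\in\R^2\setminus\{0\}$ define the symmetric $m\times m$ matrix $K(k)$ by
\begin{equation}\label{eK}
b\cdot K(k)b=\min\{X\cdot\bC X:\ X\in\M,\ Xk^\perp=b\}.
\end{equation}
The competitors differ by matrices $z\otimes k$. So by \eqref{eLH} there is a unique minimizer, characterized by $(\bC X)k=0$. The function $K$ is smooth, even, and homogeneous of degree $-2$. With $k_\theta=(\cos\theta,\sin\theta)$, set
\begin{equation}\label{eW}
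W(x)=-\frac1{4\pi^2}\int_0^{2\pi}K(k_\theta)\log|k_\theta\cdot x|\,d\theta.
\end{equation}
This is a constant matrix times $\log|x|$, plus a smooth function of $x/|x|$. The energy that continuum elasticity assigns to the dislocations (see \cite{HL}) is
\[
\mathcal E(x_1,\dotsc,x_n)=\sum_{i<j}b_i\cdot W(x_i-x_j)b_j-\sum_ib_i\cdot\bS x_i^\perp.
\]
Throughout the paper $r=\min_{i\ne j}|x_i-x_j|$.

\begin{theo}\label{tA}
Assume {\rm(A1)} and {\rm(A2)}. There are $\al>0$ and a function $c:\R^m\to(0,\infty)$, both depending only on $V$, such that for any $b_1,\dotsc,b_n\in\R^m$ with sum zero we have as $r\to\infty$
\begin{equation}\label{eA}
\omega(x_1,\dotsc,x_n)=c(b_1)\cdots c(b_n)\,e^{-\mathcal E(x_1,\dotsc,x_n)}\big(1+O(r^{-\al})\big).
\end{equation}
The implied constant depends only on $V$ and $b_1,\dotsc,b_n$.
\end{theo}

\begin{theo}\label{tB}
Under the same assumptions, let $\mathbf F=-\partial\mathcal E/\partial x_1$ be the Peach--Koehler force on the first dislocation. There is $\al'>0$, depending only on $V$, such that for each fixed $h\in\Z^2$ we have as $r\to\infty$
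\begin{equation}\label{eB}
\log\frac{\omega(x_1+h,x_2,\dotsc,x_n)}{\omega(x_1,x_2,\dotsc,x_n)}=h\cdot\mathbf F+O(r^{-1-\al'}).
\end{equation}
\end{theo}

\noindent{\it Remark $1$.} The force exerted by the other dislocations is $O(1/r)$, which is smaller than the error in \eqref{eA}. So Theorem \ref{tB} cannot be obtained by dividing two instances of \eqref{eA}.

\medskip
\noindent{\it Remark $2$.} In the scalar example with $\phi$ even, symmetry gives $\bS=0$ and $\bC=\tau I$. Then \eqref{eA} becomes Coulomb's law
\[
\omega(x_1,\dotsc,x_n)\sim\prod_ic'(b_i)\prod_{i<j}|x_i-x_j|^{\tau b_ib_j/2\pi}.
\]
If $m=2$ and $\bC$ is isotropic with Lam\'e constants $\lambda_0,\mu_0$, then $b\cdot K(k_\theta)b=Y(b\cdot k_\theta^\perp)^2$, where $Y=4\mu_0(\lambda_0+\mu_0)/(\lambda_0+2\mu_0)$. Up to a constant multiple of $b\cdot b'$, which can be absorbed in the core constants,
\[
b\cdot W(x)b'=-\frac Y{4\pi}\left(b\cdot b'\,\log|x|-\frac{(b\cdot x)(b'\cdot x)}{|x|^2}\right).
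\]
This is the interaction used in \cite{NH,Y}.

\section{The free energy as a function on $\ell^p$}

Write $B_R(x)=\{y:|y-x|_\infty\le R\}$ and $B_R=B_R(0)$. Fix an integer $\ell\ge1$ with $\Gamma\subset B_{\ell/2}$. Then $\sigma(\eta)(x)$ and $A(\eta)(x,y)$ depend only on the values of $\eta$ in $B_\ell(x)$, and $A(\eta)(x,y)=0$ for $y\notin B_\ell(x)$. We identify functions on $\T_N$ with periodic functions on $\Z^2$. Constants denoted by $C$ never depend on $N$.

Call an operator \emph{admissible} if it is an average of operators $A(\eta)$. In particular
\begin{equation}\label{esec}
\sigma(\eta)-\sigma(\eta')=\bar A(\eta-\eta'),\qquad \bar A=\int_0^1A\big(s\eta+(1-s)\eta'\big)\,ds,
\end{equation}
with $\bar A$ admissible. Admissible operators are symmetric, and their kernels are uniformly bounded and have range $\ell$. On $\T_N$ they satisfy
\begin{equation}\label{estab}
\langle\zeta,A\zeta\rangle\ge\lambda\langle\zeta,\zeta\rangle\qquad\text{for }\zeta=z\otimes k+\nabla v,
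\end{equation}
for all $z\in\R^m$, $k\in\R^2$ and periodic $v$. Indeed, let $\chi$ be a smooth bump function, and apply (A2) to
\[
\chi(x/L^2)\big(Lz\sin(k\cdot x/L)+v(x)\cos(k\cdot x/L)\big).
\]
The gradient of this displacement is $\chi(x/L^2)\cos(k\cdot x/L)\zeta(x)+O(1/L)$. Dividing by $L^4$ and letting $L\to\infty$ gives \eqref{estab}.

Attach independent two-sided $\R^m$-valued Brownian motions $\mathcal B(t,x)$ to the sites of $\Z^2$. On $\T_N$ we use those in a fundamental square centered (up to rounding) at the origin. Consider the Langevin equation
\[
du=-\nabla^*\sigma(\be+\nabla u)\,dt+\sqrt2\,d\mathcal B,
\]
projected onto displacements with sum zero. By \eqref{estab} its solutions approach each other exponentially fast, so it has a unique stationary\footnote{We call a random field \emph{stationary} if it is a function of the Brownian increments that commutes with time shifts. Stationary fields are thus automatically jointly stationary.} solution $u^\be$. This process is reversible, and its law at a fixed time is $Z_N(\be)^{-1}e^{-H(\be+\nabla u)}du$. Set
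\[
\eta^\be=\be+\nabla u^\be,\qquad\bar\eta^\be=\E\,\eta^\be,\qquad\bar\sigma^\be=\E\,\sigma(\eta^\be).
\]
Differentiation under the integral sign gives $DF_N(\be)=\bar\sigma^\be$. For a constant strain $P$, translation invariance gives $\E u^P=0$, $\bar\eta^P=P$ and $\bar\sigma^P=Df_N(P)$.

By \eqref{estab} the law of $\nabla u^\be$ is uniformly log-concave. The Bakry--\'Emery concentration inequality (see \cite{Led}) states that if $\Psi$ has Lipschitz constant $L$ for the $\ell^2$ norm, then
\begin{equation}\label{econc}
\E\exp\big(\Psi(\eta^\be)-\E\Psi(\eta^\be)\big)\le e^{L^2/2\lambda}.
\end{equation}
For a random variable $X$, write $X\prec t$ if $(\E|X|^\nu)^{1/\nu}\le C_\nu t$ for every $\nu\ge1$. Thus $\Psi-\E\Psi\prec L$. Summing the gradient along a shortest path, we get in particular
\begin{equation}\label{efluc}
u^\be(x)-u^\be(y)-\E\big(u^\be(x)-u^\be(y)\big)\prec|x-y|^{1/2}.
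\end{equation}

For a stationary field $g$ on $\T_N$ put $\|g\|_q^q=\E\sum_x|g(0,x)|^q$. For deterministic fields this is the $\ell^q$ norm. The next lemma is a form of Meyers' estimate \cite{Mey}. It fixes the exponent $p$ for the rest of the paper.

\begin{lem}\label{tmey}
There is $p\in(2,2+\kappa]$, depending only on $V$, such that the following holds for $q\in\{2,p\}$. If $A$ is a stationary admissible operator and $g$ is a stationary strain with $\|g\|_q<\infty$, then
\begin{equation}\label{elin}
\partial_tw+\nabla^*(A\nabla w+g)=0
\end{equation}
has a unique square integrable stationary solution with sum zero, and
\begin{equation}\label{emey}
\|\nabla w\|_q\le C\|g\|_q.
\end{equation}
The same is true with $-\partial_t$ in place of $\partial_t$. Moreover, \eqref{emey} holds in the norm of $L^q(\R\times\T_N)$ for any time-dependent admissible $A$ and any solution of \eqref{elin} that is compactly supported in time.
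\end{lem}

\begin{proof}
Let $\Lambda>\lambda$ bound the $\ell^2$ operator norms of all admissible operators, and set
\[
(Tg)(t)=\Lambda\int_0^\infty\nabla e^{-s\Lambda\nabla^*\nabla}\nabla^*g(t-s)\,ds,\qquad J=T(1-A/\Lambda).
\]
By Duhamel's formula, solving \eqref{elin} amounts to solving $\nabla w=J\nabla w-\Lambda^{-1}Tg$.

We claim that $T$ has norm at most $1$ on $L^2$ and at most $C$ on $L^4$. Insert a factor $e^{-\ep s}$ in its definition. On $\R\times\Z^2$ we then have a convolution with an integrable kernel, which acts on the rows of $g$ by the Fourier multiplier
\begin{equation}\label{exi}
\frac{\Lambda\,\xi\xi^*}{\ep+i\tau+\Lambda|\xi|^2},\qquad\xi=\xi(k)=(e^{ik_1}-1,\,e^{ik_2}-1).
\end{equation}
This matrix has norm at most 1. On $\R\times[-\pi,\pi]^2$ it remains bounded, uniformly in $\ep$, after applying any subset of the operators $\tau\partial_\tau$, $k_1\partial_{k_1}$, $k_2\partial_{k_2}$. By the Marcinkiewicz theorem \cite[Chapter IV]{St} it is an $L^4$ multiplier, uniformly in $\ep$. The transference principle \cite{CW} states that an $L^q$ bound for convolution with an integrable kernel on $\R\times\Z^2$ holds, with the same constant, for the operator induced by any measure preserving action of this group. We apply it to the action on the product of the probability space with $\T_N$, and to the action on $\R\times\T_N$. Letting $\ep\to0$ with $N$ fixed proves the claim in both settings.

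Let $\Pi$ be the orthogonal projection onto gradients. Then $T=\Pi T\Pi$, and $\Pi(1-A/\Lambda)\Pi$ has norm at most $1-\lambda/\Lambda$ by \eqref{estab}. So $J^j$ has norm at most $2(1-\lambda/\Lambda)^{j-1}$ on $L^2$, and at most $C^j$ on $L^4$. By the Riesz--Thorin theorem its norm on $L^p$ decays geometrically if $p$ is close enough to 2. Summing the Neumann series gives existence, uniqueness and \eqref{emey}. The proof for $-\partial_t$ is the same.
\end{proof}

For a stationary admissible $A$ and a deterministic strain $\ga$, let $w$ solve \eqref{elin} with $g=A\ga$, and define
\[
\zeta_A\ga=\ga+\nabla w,\qquad Q_A\ga=\E[A\,\zeta_A\ga].
\]
Define $\zeta^*_A\ga$ like $\zeta_A\ga$, but with $-\partial_t$ in place of $\partial_t$.

\begin{prop}\label{treg}
The function $F_N$ is of class $C^2$, with $D^2F_N(\be)=Q_{A(\eta^\be)}$. We have
\begin{align}
\|\eta^\be-\eta^{\be'}\|_q&\le C\|\be-\be'\|_q,\qquad q\in\{2,p\},\label{elip}\\
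|D^2F_N(\be)[\ga,\ga']|&\le C\|\ga\|_2\|\ga'\|_2,\label{ebd}\\
\big|\big(D^2F_N(\be)-D^2F_N(\be')\big)[\ga,\ga']\big|&\le C\|\be-\be'\|_p^{p-2}\|\ga\|_p\|\ga'\|_p.\label{ehol}
\end{align}
\end{prop}

\begin{proof}
Subtract the Langevin equations for $\be$ and $\be'$. The noise cancels, and with $\bar A$ as in \eqref{esec} we get
\begin{equation}\label{ediff}
\eta^\be-\eta^{\be'}=\zeta_{\bar A}(\be-\be'),\qquad\bar\sigma^\be-\bar\sigma^{\be'}=Q_{\bar A}(\be-\be').
\end{equation}
Lemma \ref{tmey} gives \eqref{elip}, and shows that the operators $Q_A$ are uniformly bounded on $\ell^2$.

For two stationary admissible operators we have
\begin{equation}\label{eres}
\langle\ga',(Q_A-Q_{A'})\ga\rangle=\E\langle\zeta^*_{A'}\ga',(A-A')\zeta_A\ga\rangle.
\end{equation}
To see this, write $\zeta_A\ga-\zeta_{A'}\ga=\nabla v$, $\zeta^*_{A'}\ga'=\ga'+\nabla w^*$ and $g=(A-A')\zeta_A\ga+A'\nabla v$. Then $\partial_tv=-\nabla^*g$ and $\partial_tw^*=\nabla^*A'\zeta^*_{A'}\ga'$. The left hand side of \eqref{eres} is $\E\langle\zeta^*_{A'}\ga'-\nabla w^*,g\rangle$. It differs from the right hand side by $\E\,\partial_t\langle w^*,v\rangle$, which vanishes by stationarity.

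Since $p-2\le\kappa$, assumption (A1) gives
\begin{equation}\label{eAA}
|A(\eta)(x,y)-A(\eta')(x,y)|\le C\min\Big(1,\max_{B_\ell(x)}|\eta-\eta'|\Big)^{p-2}.
\end{equation}
Take $A'=A(\eta^{\be'})$, and let $A$ be either $\bar A$ or $A(\eta^\be)$. By H\"older's inequality with exponents $p$, $p/(p-2)$, $p$, together with Lemma \ref{tmey} and \eqref{elip}, the quantity \eqref{eres} is bounded by the right hand side of \eqref{ehol}. The first choice of $A$, combined with \eqref{ediff}, shows that $DF_N$ is differentiable and has the stated derivative. The second choice gives \eqref{ehol}.
\end{proof}

Taking constant strains, we see that $D^2f_N$ is bounded and H\"older continuous of exponent $p-2$, uniformly in $N$. Furthermore, $\bC_N=D^2f_N(0)$ satisfies \eqref{eLH}. Indeed, let $P=z\otimes k$, $A=A(\eta^0)$ and $\zeta=\zeta_AP=P+\nabla w$. Stationarity gives $\E\langle\nabla w,A\zeta\rangle=0$, so by \eqref{estab}
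\[
N^2\,P\cdot\bC_NP=\E\langle\zeta,A\zeta\rangle\ge\lambda\E\langle\zeta,\zeta\rangle\ge\lambda N^2|P|^2.
\]

We will also need the following bound on the entries of the Hessian\footnote{For $|x-y|_\infty>\ell$ these entries are the negatives of the covariances between the stresses at $x$ and at $y$.}. Its proof is given in Section 8, and does not use Sections 5--7.

\begin{prop}\label{tdec}
Let $M,\ep>0$. For all $\be$ with $\|\be\|_p\le M$ and all $x,y\in\T_N$,
\begin{equation}\label{edec}
\left|\frac{\partial^2F_N(\be)}{\partial\be(x)\,\partial\be(y)}\right|\le C_{M,\ep}\,(1+|x-y|)^{-2+\ep},
\end{equation}
where $|x-y|$ is the distance on the torus.
\end{prop}

\section{The thermodynamic limit}

Let $U_R=(-R^2,R^2)\times B_R$, and denote by $[g]_R$ the root mean square of $g$ over $U_R$. Set $\osc_Rv=R^{-1}[v-(v)_R]_R$, where $(v)_R(t)$ is the mean of $v(t,\cdot)$ over $B_R$. We need Caccioppoli's inequality in the following form.

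\begin{lem}\label{tcac}
Let $R\ge10\ell$, and let $A$ be a time-dependent admissible operator. If $\partial_tv+\nabla^*(A\nabla v+g)=0$ on $U_{3R}$, then
\[
[\nabla v]_R\le C\big(\osc_{3R}v+[g]_{3R}\big).
\]
\end{lem}

\begin{proof}
Let $\chi:\Z^2\to[0,1]$ equal 1 on $B_{R+1}$ and 0 outside $B_{2R}$, with $|\nabla\chi|\le C/R$. Let $\tilde v$ be $v$ minus its spatial mean with weight $\chi^2$. Then
\[
\tfrac12\partial_t\langle\chi\tilde v,\chi\tilde v\rangle=-\langle\chi^2\tilde v,\mathcal L\tilde v\rangle-\langle\nabla(\chi^2\tilde v),g\rangle,\qquad\mathcal L=\nabla^*A\nabla.
\]
Since $\mathcal L$ is symmetric,
\[
\langle\chi^2\tilde v,\mathcal L\tilde v\rangle=\langle\chi\tilde v,\mathcal L\chi\tilde v\rangle+\tfrac12\sum_{x,y}(\chi(x)-\chi(y))^2\,\tilde v(x)\cdot\mathcal L(x,y)\tilde v(y).
\]
Apply (A2) to the first term on the right, and use $|\nabla(\chi^2\tilde v)|\le|\nabla(\chi\tilde v)|+C|\tilde v|/R$. We obtain
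\[
\partial_t\langle\chi\tilde v,\chi\tilde v\rangle+\lambda\sum_{B_R}|\nabla v|^2\le C\sum_{B_{3R}}\big(R^{-2}|\tilde v|^2+|g|^2\big).
\]
Also $\sum_{B_{3R}}|\tilde v|^2\le C\sum_{B_{3R}}|v-(v)_{3R}|^2$. Integrating against a cutoff in time with derivative $O(R^{-2})$ proves the lemma.
\end{proof}

It follows that two crystals driven by the same noise are close wherever their mean strains are close.

\begin{lem}\label{tcomp}
Let $R\ge10\ell$ and $N,N'\ge10R$. If $\be$ is a strain on $\T_N$ and $\be'$ is a strain on $\T_{N'}$, then
\[
[\eta^\be-\eta^{\be'}]_R\prec R^{-1/2}+[\bar\eta^\be-\bar\eta^{\be'}]_{4R}.
\]
\end{lem}

\begin{proof}
Put $v=(u^\be-\E u^\be)-(u^{\be'}-\E u^{\be'})$ and $D=\bar\eta^\be-\bar\eta^{\be'}$, so that $\eta^\be-\eta^{\be'}=\nabla v+D$. The two noises agree on $B_{4R}$ up to a function of time alone. After adding such a function to $v$, we therefore have $\partial_tv+\nabla^*\bar A(\nabla v+D)=0$ on $U_{3R}$. By \eqref{efluc} and Minkowski's inequality, $\osc_{3R}v\prec R^{-1/2}$. Now apply Lemma \ref{tcac}.
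\end{proof}

\begin{prop}\label{tlim}
The functions $f_N$ converge in $C^2_{\rm loc}$, and their limit satisfies \eqref{eLH}. On the space of strains supported in any given finite set, the functions $F_N$ converge in $C^2_{\rm loc}$ to a finite limit $F$.
\end{prop}

\begin{proof}
Let $\Psi$ be a Lipschitz function of finitely many values of the strain, and let $N'\ge N$. Apply Lemma \ref{tcomp} with $\be=\be'=P$ and $R=N/10$, and average over the translates of $\Psi$ inside $B_R$. By translation invariance, the expectations of $\Psi(\eta^P)$ on the two tori differ by $O(N^{-1/2})$, uniformly in $P$. In particular $Df_N$ converges uniformly, and so $f_N$ converges.

For finitely supported $\be$ we have $e^{-F_N(\be)}=\E\,e^{-\Psi(\eta^0)}$, where $\Psi(\eta)=H(\eta+\be)-H(\eta)$. Both $\Psi$ and the truncations $\min(e^{-\Psi},L)$ are functions of the above kind, so their expectations converge. By \eqref{econc}, $e^{-\Psi}$ is uniformly integrable. Hence $\E\,e^{-\Psi}$ converges, and by Jensen's inequality its limit is positive.

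Convergence in $C^2_{\rm loc}$ follows from \eqref{ebd}, \eqref{ehol} and the Arzel\`a--Ascoli theorem. The inequality \eqref{eLH} is inherited from $\bC_N$.
\end{proof}

The bounds \eqref{ebd}, \eqref{ehol} and \eqref{edec} thus hold for $F$ as well. Let $Q=D^2F(0)$, and define the \emph{anharmonic part} $\Phi$ of the free energy by
\begin{equation}\label{esplit}
F(\be)=\bS\cdot\sum_x\be(x)+\tfrac12\langle\be,Q\be\rangle+\Phi(\be).
\end{equation}
Each of the three terms is invariant under translations, and under adding to $\be$ the gradient of a finitely supported displacement. Integrating \eqref{ehol} twice we get
\begin{equation}\label{ePhi}
|\Phi(\be)-\Phi(\be')|\le C\big(\|\be\|_p+\|\be'\|_p\big)^{p-1}\|\be-\be'\|_p.
\end{equation}
Therefore $\Phi$ extends continuously to $\ell^p(\Z^2)$, and \eqref{ePhi} remains valid there.

\section{The asymptotics of the quadratic term}

By \eqref{ebd}, $Q$ is a bounded convolution operator on $\ell^2$. Let $\hat Q(k)$, $k\in[-\pi,\pi]^2$, be its symbol, for the Fourier transform $\hat\be(k)=\sum_x\be(x)e^{-ik\cdot x}$. It is a Hermitian operator on complex $m\times2$ matrices. Let $\xi$ be as in \eqref{exi}, and put $\al_1=(p-2)/8$.

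\begin{prop}\label{tsym}
For almost every $k$ we have $\hat Q(k)(z\otimes\xi)=0$ for all $z\in\C^m$, and for all complex matrices $P$
\begin{equation}\label{esym}
\big|\overline P\cdot\hat Q(k)P-\overline b\cdot K(k)b\big|\le C|k|^{\al_1}|P|^2,\qquad\text{where }b=Pk^\perp.
\end{equation}
\end{prop}

\begin{proof}
Let $\hat Q_N$ be the symbol of $Q_N=D^2F_N(0)$, defined for $k\in\frac{2\pi}N\Z^2$. Extended as step functions, the $\hat Q_N$ are uniformly bounded and converge weakly to $\hat Q$. Since $\bC_N\to\bC$, it is enough to prove the statement for $\hat Q_N$ and $k\ne0$, with $\bC_N$ in place of $\bC$. The first assertion holds because $F_N$ is invariant under adding gradients. In the second we may assume that $|P|=1$ and that $|k|$ is small.

Consider the wave
\[
\be(x)=a\big(Pe^{ik\cdot x}+\overline Pe^{-ik\cdot x}\big),\qquad a=|k|^{1/8},
\]
and write $\bar\eta=\bar\eta^\be$, $\bar\sigma=\bar\sigma^\be$. Translating $\be$ translates $\bar\eta$, so \eqref{elip} gives
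\begin{equation}\label{eslow}
N^{-1}\|\bar\eta\|_2\le Ca,\qquad N^{-1}\|\bar\eta(\cdot+y)-\bar\eta\|_2\le Ca|k||y|.
\end{equation}

Let $R=|k|^{-1/2}$. Since $N\ge2\pi/|k|$, we can apply Lemma \ref{tcomp}, centered at any $x_0\in\T_N$, to $\be$ and the constant strain $\be'=\bar\eta(x_0)$ on the same torus. Recall that $\bar\sigma^{\be'}=Df_N(\bar\eta(x_0))$, and that $\sigma$ and $Df_N$ are Lipschitz. We get
\[
\frac1{R^2}\sum_{x\in B_{R/2}(x_0)}\big|\bar\sigma(x)-Df_N(\bar\eta(x))\big|^2\le\frac CR+\frac C{R^2}\sum_{x\in B_{4R}(x_0)}|\bar\eta(x)-\bar\eta(x_0)|^2.
\]
Averaging over $x_0$ and using \eqref{eslow},
\begin{equation}\label{eloc}
N^{-1}\|\bar\sigma-Df_N(\bar\eta)\|_2\le C\big(R^{-1/2}+a|k|R\big)\le C|k|^{1/4}.
\end{equation}

We now compute the coefficient of $e^{ik\cdot x}$ in $\bar\sigma$ in two ways. By \eqref{ehol},
\[
|\langle\bar\sigma-Df_N(0)-Q_N\be,\ga\rangle|\le C\|\be\|_p^{p-1}\|\ga\|_p.
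\]
Taking for $\ga$ waves of unit amplitude, we see that the coefficient is $a\hat Q_N(k)P+O(a^{p-1})$.

On the other hand $\bar\eta-\be$ is a gradient, so the coefficient of $e^{ik\cdot x}$ in $\bar\eta$ has the form $a(P+z\otimes\xi)$, with $|z||\xi|\le C$ by \eqref{eslow}. We have $Df_N(\bar\eta)=Df_N(0)+\bC_N\bar\eta+O(|\bar\eta|^{p-1})$, and the mean of $|\bar\eta|^{p-1}$ over the torus is $O(a^{p-1})$, since $p\le3$. Using \eqref{eloc} and dividing by $a$, we conclude that
\begin{equation}\label{eQC}
\hat Q_N(k)P=\bC_N(P+z\otimes\xi)+O\big(a^{p-2}+|k|^{1/4}/a\big)=\bC_NX+O(|k|^{\al_1}),
\end{equation}
where $X=P+iz\otimes k$. In the last step we used $\xi=ik+O(|k|^2)$.

The left hand side of \eqref{eQC} is orthogonal to all matrices $z'\otimes\xi$. Hence $(\bC_NX)k=O(|k|^{1+\al_1})$. Also $Xk^\perp=b$. Let $X_*$ be the complex matrix with $X_*k^\perp=b$ and $(\bC_NX_*)k=0$. Then $X-X_*$ has the form $z'\otimes k$, so \eqref{eLH} gives $X-X_*=O(|k|^{\al_1})$. Therefore
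\[
\overline P\cdot\hat Q_N(k)P=\overline{(P+z\otimes\xi)}\cdot\hat Q_N(k)P=\overline{X_*}\cdot\bC_NX_*+O(|k|^{\al_1}).
\]
By \eqref{eK}, applied to the real and imaginary parts of $b$, this is \eqref{esym}.
\end{proof}

\begin{prop}\label{tquad}
There is a symmetric matrix $G_0$, depending only on $V$, such that for finitely supported $\be$ satisfying \eqref{ecurl}
\[
\tfrac12\langle\be,Q\be\rangle=\sum_{i<j}b_i\cdot W(x_i-x_j)b_j-\tfrac12\sum_ib_i\cdot G_0b_i+O(r^{-\al_1/7}).
\]
\end{prop}

\begin{proof}
Define the Hermitian matrix $\tilde K(k)$ by $\overline b\cdot\tilde Kb=\overline{P_b}\cdot\hat QP_b$, where $P_b=b\otimes\overline{\xi^\perp}/|\xi|^2$. Since $P_bk^\perp=(-i+O(|k|))b$, Proposition \ref{tsym} gives
\begin{equation}\label{eKK}
\tilde K(k)=K(k)+O(|k|^{\al_1-2}).
\end{equation}
The Fourier transform of \eqref{ecurl} reads $\hat\be\xi^\perp=\hat b$, with $\hat b(k)=\sum_jb_je^{-ik\cdot x_j}$. So $\hat\be-P_{\hat b}$ has the form $z\otimes\xi$, and is annihilated by $\hat Q$. By Plancherel's identity and $\sum_j b_j=0$,
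\[
\langle\be,Q\be\rangle=\sum_{i\ne j}b_i\cdot G(x_i-x_j)b_j,\qquad G(x)=\int_{[-\pi,\pi]^2}(e^{ik\cdot x}-1)\tilde K(k)\,\frac{dk}{4\pi^2}.
\]
As $Q$ is real and symmetric, $G$ is real and $G(-x)=G(x)^T$. It suffices to show that
\begin{equation}\label{eG}
G(x)=W(x)+G_0+O(|x|^{-\al_1/7})
\end{equation}
for some constant matrix $G_0$. Indeed, $G_0$ is then symmetric, and neutrality gives $\sum_{i\ne j}b_i\cdot G_0b_j=-\sum_ib_i\cdot G_0b_i$.

Let $\chi$ be a smooth function on $[0,\infty)$ that equals 1 on $[0,\frac12]$ and 0 on $[1,\infty)$. For all real $s\ne0$,
\[
\int_0^\infty(\cos\rho s-1)\chi(\rho)\frac{d\rho}\rho=-\log|s|+{\rm const}+O(|s|^{-1/2}).
\]
Using polar coordinates, we see that if $\tilde K$ is replaced by $\chi(|k|)K(k)$ in the definition of $G$, the result is $W(x)$ plus a constant plus $O(|x|^{-1/2})$.

It remains to bound the Fourier coefficients of the integrable function $E=\tilde K-\chi(|k|)K$. Let $0<\delta<1$. By \eqref{eKK}, those of $\chi(|k|/\delta)E$ are $O(\delta^{\al_1})$. Each entry of $(1-\chi(|k|/\delta))E$ is a sum of boundedly many products of two factors. The first factor is either 1 or an entry of $\hat Q$, so by Proposition \ref{tdec} its Fourier coefficients are $O((1+|x|)^{-1})$. The second is smooth and periodic, with derivatives of order at most four bounded by $C\delta^{-6}$, so its Fourier coefficients are $O(\delta^{-6}(1+|x|)^{-4})$. Those of the product are therefore $O(\delta^{-6}|x|^{-1})$. Choosing $\delta=|x|^{-1/7}$ proves \eqref{eG}.
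\end{proof}

\section{Proof of Theorem \ref{tA}}

We have $\omega=e^{-F(\be)}$, and we go through the three terms of \eqref{esplit}. Multiplying \eqref{ecurl} by the coordinate functions and summing by parts gives
\[
\sum_x\be(x)=-\sum_ib_i\otimes x_i^\perp.
\]
So the first term is $-\sum_ib_i\cdot\bS x_i^\perp$. The second is given by Proposition \ref{tquad}. We are left with $\Phi(\be)$.

Let $\mathfrak a$ be the potential kernel of $\Z^2$, normalized so that $\nabla^*\nabla\mathfrak a=-\delta_0$. It satisfies $\mathfrak a(x)=\frac1{2\pi}\log|x|+{\rm const}+O(|x|^{-2})$ (see \cite[\S4.4]{LL}). The strain
\[
\be_b=b\otimes(\nabla_2^*\mathfrak a,\,-\nabla_1^*\mathfrak a)
\]
has curl $b\delta_0$, and $|\be_b(x)|\le C|b|/(1+|x|)$. In particular $\be_b\in\ell^p$. Put $\be^\circ=\sum_i\be_{b_i}(\cdot-x_i)$.

The difference $\be-\be^\circ$ is curl-free, so it equals $\nabla v$ for a displacement $v$ of at most logarithmic growth. With $\chi$ as in the previous section, consider the strains $\be-\nabla(\chi(|x|/L)v)$. They are finitely supported and satisfy \eqref{ecurl}. Since $p>2$, they converge to $\be^\circ$ in $\ell^p$ as $L\to\infty$. This has two consequences. First, $\Phi(\be)=\Phi(\be^\circ)$. Second, the finitely supported solution of \eqref{ecurl} can be chosen so that
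\begin{equation}\label{eM}
\|\be\|_p\le1+C\sum_i|b_i|,
\end{equation}
wherever the dislocations are.

Let $\rho=r^{1/3}$, and let $\ga_i$ be the restriction of $\be_{b_i}(\cdot-x_i)$ to $B_\rho(x_i)$. Then
\[
\|\ga_i\|_p\le C,\qquad\|\ga_i\|_1\le C\rho,\qquad\|\be_{b_i}(\cdot-x_i)-\ga_i\|_p\le C\rho^{-(p-2)/p}.
\]
For $\ga=\ga_1+\dots+\ga_{j-1}$ we have
\[
\Phi(\ga+\ga_j)-\Phi(\ga)-\Phi(\ga_j)=\int_0^1\!\!\int_0^1\big(D^2F(s\ga+t\ga_j)-D^2F(0)\big)[\ga,\ga_j]\,ds\,dt.
\]
For large $r$ the supports of $\ga$ and $\ga_j$ are at distance at least $r/2$. By Proposition \ref{tdec} with $\ep=1$, the integral is $O(\rho^2/r)=O(r^{-1/3})$. Sum over $j$, and use \eqref{ePhi} to remove the truncations. We obtain
\[
\Phi(\be)=\sum_i\Phi(\be_{b_i})+O\big(r^{-(p-2)/(3p)}\big).
\]
This proves \eqref{eA}, with $\al=(p-2)/56$ and
\[
c(b)=\exp\big(\tfrac12\,b\cdot G_0b-\Phi(\be_b)\big).
\]
\qed

\section{Proof of Theorem \ref{tB}}

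The second derivatives of $W$ are $O(|x|^{-2})$. It is therefore enough to treat the case when $h$ is one of $\pm e_1,\pm e_2$, as the general case follows by adding up unit steps. For integers $0\le j\le r/4$ set
\[
\psi(j)=-\log\omega(x_1+jh,x_2,\dotsc,x_n).
\]

We first bound the second differences of $\psi$. Let $\be$ represent the configuration $x_1+jh,x_2,\dotsc,x_n$, and choose it to satisfy \eqref{eM}. To move one dislocation by $h$, it suffices to add to $\be$ a bounded strain supported at a single site next to it. Let $\ga$ be the strain that moves the first dislocation by $h$, and $\ga'$ the strain that moves all the others by $h$. Since $\omega$ is translation invariant,
\[
F(\be+\ga)=\psi(j+1),\qquad F(\be+\ga')=\psi(j-1),\qquad F(\be+\ga+\ga')=F(\be)=\psi(j).
\]
A second difference in the position of one dislocation is thus a mixed difference of $F$ at distant sites. By Proposition \ref{tdec} with $\ep=\al/2$,
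\begin{equation}\label{esd}
\psi(j+1)-2\psi(j)+\psi(j-1)=-\int_0^1\!\!\int_0^1D^2F(\be+s\ga+t\ga')[\ga,\ga']\,ds\,dt=O(r^{-2+\al/2}).
\end{equation}

Now let
\[
\Delta(j)=\psi(j)-\mathcal E(x_1+jh,x_2,\dotsc,x_n)+\sum_i\log c(b_i).
\]
By Theorem \ref{tA}, $\Delta(j)=O(r^{-\al})$. By \eqref{esd}, the second differences of $\Delta$ are $O(r^{-2+\al/2})$. Hence for integers $1\le L\le r/4$
\[
|\Delta(1)-\Delta(0)|\le\frac{|\Delta(L)-\Delta(0)|}L+CLr^{-2+\al/2}.
\]
For $L=\lfloor r^{1-3\al/4}\rfloor$ both terms are $O(r^{-1-\al/4})$. Finally, moving $x_1$ by $h$ changes $\mathcal E$ by $-h\cdot\mathbf F+O(r^{-2})$. This proves \eqref{eB}, with $\al'=\al/4$.\qed

\section{The decay of the entries of the Hessian}

This section contains the proof of Proposition \ref{tdec}. We show that, outside an event of very small probability, solutions of the linearized dynamics are nearly as regular on large scales as solutions of a system with constant coefficients. The first step is deterministic, and follows the compactness method of \cite{AL}.

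Let $C_1$ be a bound for the norms of all the tensors $\bC_N$. We say that a time-dependent admissible operator $A$ is \emph{$\delta$-good on $U_R$} if there is a symmetric operator $\bC'$ on $\M$, of norm at most $C_1$ and satisfying \eqref{eLH}, with the following property. For each $P$ in the standard basis of $\M$ there are fields $\varphi_P$, $g_P$ with $\partial_t\varphi_P+\nabla^*g_P=0$ on $U_R$, such that
\begin{align}
\osc_R\varphi_P&\le\delta,\label{ega}\\
R^{-4}\Big|\int_I\sum_{x\in B}(g_P-\bC'P)\,dt\Big|&\le\delta,\label{egb}\\
[g_P-A(P+\nabla\varphi_P)]_R&\le\delta,\label{egc}
\end{align}
where \eqref{egb} is required for all intervals $I$ and lattice squares $B$ with $I\times B\subset U_R$. We extend $\varphi_P$ and $g_P$ to all $P\in\M$ by linearity.

\begin{lem}\label{tstep}
There is a constant $C_0\ge1$ such that for every $\theta\in(0,\frac1{100})$ one can find $\delta>0$ with the following property. If $R\ge1/\delta$, if $A$ is $\delta$-good on $U_R$, and if $\partial_tw+\nabla^*A\nabla w=0$ on $U_R$, then
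\begin{equation}\label{estep}
[\nabla w]_{\theta R}\le C_0[\nabla w]_R.
\end{equation}
\end{lem}

\begin{proof}
Fix $\theta$, and consider any sequence of such data with $\delta\to0$, $R\to\infty$ and $[\nabla w]_R=1$. It is enough to show that along a subsequence $\limsup[\nabla w]_{\theta R}$ is bounded by a constant depending only on $V$.

Let $\mathcal U_s=(-s^2,s^2)\times(-s,s)^2$, and rescale $w$ to $R^{-1}w(R^2t,\lfloor Rx\rfloor)$. The rescaled gradients $\nabla w$ and fluxes $A\nabla w$ are bounded in $L^2(\mathcal U_{1/2})$. The first bound shows that the rescaled functions are uniformly close in $L^2$ to their spatial mollifications. The second, together with the equation, shows that these mollifications are equicontinuous in time. So after subtracting constants and passing to a subsequence, the rescaled functions converge strongly in $L^2(\mathcal U_{1/4})$ to some $w_\infty$, their gradients converge weakly to $\nabla w_\infty$, their fluxes converge weakly to some $j_\infty$, and the tensors $\bC'$ converge to some $\bC_\infty$. In the limit $\partial_tw_\infty=\operatorname{div}j_\infty$.

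We claim that $j_\infty=\bC_\infty\nabla w_\infty$. Almost every point of $\mathcal U_{1/4}$ is an $L^2$ Lebesgue point of $\nabla w_\infty$ and $j_\infty$ with respect to parabolic cylinders. Fix such a point, and let $P$ be the value of $\nabla w_\infty$ there. In this paragraph all cylinders are centered at this point, or at the corresponding lattice point. The function $v=w-Px-\varphi_P$ satisfies
\[
\partial_tv+\nabla^*(A\nabla v+g)=0,\qquad g=A(P+\nabla\varphi_P)-g_P.
\]
Let $s>0$ be small. By Lemma \ref{tcac}, \eqref{ega}, \eqref{egc}, the strong convergence, and Poincar\'e's inequality in space for $w_\infty-Px$,
\[
\limsup\,[\nabla v]_{sR}^2\le\frac C{|\mathcal U_{3s}|}\int_{\mathcal U_{3s}}|\nabla w_\infty-P|^2.
\]
The right hand side tends to 0 with $s$. Now average the identity $A\nabla w=A\nabla v+g+g_P$ over $U_{sR/2}$, and use \eqref{egb} and \eqref{egc}. We find that the mean of $j_\infty$ over $\mathcal U_{s/2}$ tends to $\bC_\infty P$ as $s\to0$. This proves the claim.

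Thus $w_\infty$ solves a parabolic system with constant coefficients satisfying \eqref{eLH}, and $\nabla w_\infty$ has $L^2$ norm at most $C$. The interior estimates for such systems\footnote{By Plancherel's identity, \eqref{eLH} gives coercivity on compactly supported functions. One then applies the energy inequality to the derivatives of $w_\infty$, and uses the Sobolev embedding.} give $|\nabla w_\infty|\le C$ on $\mathcal U_{1/8}$. By Lemma \ref{tcac} and the strong convergence,
\[
\limsup\,[\nabla w]_{\theta R}\le C\lim\osc_{3\theta R}w\le C\sup_{\mathcal U_{1/8}}|\nabla w_\infty|\le C,
\]
with constants independent of $\theta$.
\end{proof}

\begin{lem}\label{tgood}
Let $M,\delta,D>0$. If $\|\be\|_p\le M$ and $N\ge20R$, then $A(\eta^\be)$ is $\delta$-good on $U_R$ outside an event of probability at most $C_{M,\delta,D}R^{-D}$.
\end{lem}

\begin{proof}
We may assume that $R$ is large. Let $N'=\lceil20R\rceil$ and $a=R^{-1/4}$. Let $u_0$ and $u_1$ be the stationary Langevin processes on $\T_{N'}$ for the constant strains $0$ and $aP$, and let $\eta_{(0)}$ and $\eta_{(1)}$ be their strains. Set
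\[
\varphi_P=\frac{u_1-u_0}a,\qquad g_P=\frac{\sigma(\eta_{(1)})-\sigma(\eta_{(0)})}a,\qquad\bC'=\bC_{N'}.
\]
Then $\partial_t\varphi_P+\nabla^*g_P=0$. By \eqref{esec}, $g_P=\bar A\zeta$, where $\zeta=P+\nabla\varphi_P$. By Markov's inequality it suffices to show that the left hand sides of \eqref{ega}--\eqref{egc}, maximized over $I$ and $B$, are $\prec R^{-c}$ for some $c>0$.

\smallskip
$(i)$. The processes $u_0$ and $u_1$ have sum zero and expectation zero. So \eqref{efluc} gives
\begin{equation}\label{ephi}
\varphi_P(t,x)\prec R^{1/2}/a=R^{3/4},
\end{equation}
and hence $\osc_R\varphi_P\prec R^{-1/4}$.

\smallskip
$(ii)$. For a square $B\subset B_R$, the function $\sum_{x\in B}\sigma(\eta)(x)$ has Lipschitz constant $O(R)$. By \eqref{econc}, at each fixed time $\sum_B(g_P-\E g_P)\prec R^{5/4}$. There are only $O(R^3)$ squares and all moments are controlled, so the maximum over $B$ is $\prec R^{3/2}$. Moreover
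\[
\E g_P=\frac{Df_{N'}(aP)-Df_{N'}(0)}a=\bC'P+O(a^{p-2}).
\]
Integrating over time, the maximum of the left hand side of \eqref{egb} is $\prec R^{-1/2}+a^{p-2}$.

\smallskip
$(iii)$. We first bound $\zeta$ in $L^p$. Since $\varphi_P$ has sum zero, summation along rows and columns produces a strain $\Theta$ with $\nabla^*\Theta=\varphi_P$, whose $\ell^p$ norm at each time is at most $CR$ times that of $\varphi_P$. Let $\chi(t)$ equal 1 for $|t|\le4R^2$ and 0 for $|t|\ge8R^2$, with $|\chi'|\le CR^{-2}$. Then on $\R\times\T_{N'}$
\[
\partial_t(\chi\varphi_P)+\nabla^*\big(\bar A\nabla(\chi\varphi_P)+\chi\bar AP-\chi'\Theta\big)=0.
\]
The last assertion of Lemma \ref{tmey} and \eqref{ephi} show that the mean of $|\zeta|^p$ over $U_{2R}$ is $\prec1$.

Next, $\|\bar\eta^\be\|_p\le CM$ by \eqref{elip}, so $[\bar\eta^\be]_{8R}\le CMR^{-2/p}$. As $p\le3$, Lemma \ref{tcomp} gives $[\eta^\be-\eta_{(0)}]_{2R}\prec R^{-1/2}$. Let $d(t,x)=\max_y|(A(\eta^\be)-\bar A)(x,y)|$ and $s=2p/(p-2)$. By \eqref{eAA},
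\[
d(t,x)^s\le C\max_{B_\ell(x)}\big(|\eta^\be-\eta_{(0)}|+a|\zeta|\big)^2.
\]
So the mean of $d^s$ over $U_R$ is $\prec R^{-1/2}$. Since $\frac1s+\frac1p=\frac12$, H\"older's inequality gives
\[
[g_P-A(\eta^\be)\zeta]_R=[(\bar A-A(\eta^\be))\zeta]_R\prec R^{-1/(2s)}.\qedhere
\]
\end{proof}

\begin{lem}\label{tint}
Let $\|\be\|_p\le M$, $A=A(\eta^\be)$, $N\ge20R\ge20$ and $0<\ep<1$. If a stationary field $w$ satisfies $\pm\partial_tw+\nabla^*A\nabla w=0$ at the sites of $B_R(x)$, then
\[
\|1_{B_\ell(x)}\nabla w\|_2\le C_{M,\ep}\big(R^{-1+2\ep}\|1_{B_R(x)}\nabla w\|_2+R^{-10}\|\nabla w\|_p\big).
\]
\end{lem}

\begin{proof}
We may assume that $x=0$ and that $R$ is large. Choose $\theta<\frac1{100}$ so that $C_0\le\theta^{-\ep}$. For $\rho\le R$, Lemmas \ref{tstep} and \ref{tgood} show that \eqref{estep} holds for all solutions on $U_\rho$, outside an event whose probability is smaller than any power of $1/\rho$. This is a statement about the law of the path $t\mapsto A(\eta^\be(t))$. By reversibility it holds for the equation with $-\partial_t$ as well.

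Put $\mathcal D(\rho)=(\E[\nabla w]_\rho^2)^{1/2}$. Using H\"older's inequality on the exceptional event, we get for every $D$
\[
\mathcal D(\theta\rho)\le\theta^{-\ep}\mathcal D(\rho)+C_D\,\rho^{-D}\|\nabla w\|_p.
\]
Iterate this from $R$ down to the last radius $\rho=\theta^jR$ that is at least $R^\ep$. Taking $D$ large in terms of $\ep$, we obtain
\[
\mathcal D(\rho)\le R^\ep\mathcal D(R)+CR^{-11}\|\nabla w\|_p.
\]
By stationarity, $\|1_{B_\ell}\nabla w\|_2\le C\rho\,\mathcal D(\rho)$ and $\mathcal D(R)\le CR^{-1}\|1_{B_R}\nabla w\|_2$. Since $\rho\le R^\ep/\theta$, the lemma follows.
\end{proof}

\noindent{\it Proof of Proposition $\ref{tdec}$.} By \eqref{ebd} we may assume that $R=|x-y|_\infty/20$ is large. Let $\ga$ be a strain of norm 1 supported at $y$, let $A=A(\eta^\be)$, and write $\zeta_A\ga=\ga+\nabla w$. By Proposition \ref{treg},
\begin{equation}\label{eend}
|(D^2F_N(\be)\ga)(x)|=|\E(A\nabla w)(x)|\le C\|1_{B_\ell(x)}\nabla w\|_2.
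\end{equation}

Put $g=1_{B_R(x)}\nabla w$, and let $w^*$ be the stationary solution of
\[
-\partial_tw^*+\nabla^*(A\nabla w^*+g)=0.
\]
By Lemma \ref{tmey}, the norms $\|\nabla w\|_p$ and $\|\nabla w^*\|_p$ are bounded, and $\|\nabla w^*\|_2\le C\|g\|_2$. Since $\E\,\partial_t\langle w,w^*\rangle=0$, the two equations give $\E\langle\nabla w,g\rangle=\E\langle\nabla w^*,A\ga\rangle$. The equation for $w^*$ is homogeneous on $B_R(y)$, so by Lemma \ref{tint}
\[
\|g\|_2^2\le C\|1_{B_\ell(y)}\nabla w^*\|_2\le C\big(R^{-1+2\ep}\|g\|_2+R^{-10}\big).
\]
Hence $\|g\|_2\le CR^{-1+2\ep}$. The equation for $w$ is homogeneous on $B_R(x)$, so a second application of Lemma \ref{tint} bounds the right hand side of \eqref{eend} by $CR^{-2+4\ep}$. As $\ep$ is arbitrary, this proves \eqref{edec}, and completes the proofs of Theorems \ref{tA} and \ref{tB}.\qed

\section{Bound pairs and the mean step of a dislocation}

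In this section we assume that there is no ambient stress, that is, $\bS=0$.

Consider two dislocations with Burgers vectors $b$ and $-b$, and give the separation $x$ the weight $\omega(x,0)$. In the theory of Kosterlitz and Thouless \cite{KT}, the pair is \emph{bound} if its mean square size is finite. Let $\bar K$ be the mean of $K$ over the unit circle. By \eqref{eW} and Theorem \ref{tA}, $\omega(x,0)$ lies between two positive multiples of $|x|^{-b\cdot\bar Kb/2\pi}$. No slowly varying factor is left undetermined, so the borderline case is decided as well.

\begin{cor}
We have $\sum_{x\ne0}|x|^2\omega(x,0)<\infty$ if and only if $b\cdot\bar Kb>8\pi$. In the isotropic case of Remark $2$ this condition is $Y|b|^2>16\pi$.
\end{cor}

The number $16\pi$ is the one that appears in the melting criterion of \cite{KT,NH,Y}. Here $Y$ is the isothermal Young modulus of the anharmonic crystal without dislocations.

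Theorem \ref{tB} can be restated in terms of the average step of a defect, a quantity introduced for holes in lozenge tilings in \cite[Section 8]{Cdis}. Keep $x_2,\dotsc,x_n$ fixed, and let the first dislocation make one of the steps $h=\pm e_1,\pm e_2$, with probability proportional to $\omega(x_1+h,x_2,\dotsc,x_n)$. Since $\mathbf F=O(1/r)$, equation \eqref{eB} shows that this probability is $\frac14(1+h\cdot\mathbf F)+O(r^{-1-\al'})$. Summing over the four steps gives the following.

\begin{cor}
The expected step of the first dislocation is $\frac12\mathbf F+O(r^{-1-\al'})$.
\end{cor}

\section{A conjecture for the error terms}

Our exponents $\al$ and $\al'$ come from Meyers' estimate, and we do not expect them to be sharp. Heuristically, the first correction to \eqref{eA} is due to the cubic term of $f$. It couples the square of the strain of one dislocation, whose integral is logarithmic, to the strain of order $1/r$ produced by the others. This leads to the following statement, which we have not proved.

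\begin{con}
Assume in addition that $V$ is smooth, with bounded derivatives of all orders at least two. Then the error term in \eqref{eA} is $O(r^{-1}\log r)$, and the one in \eqref{eB} is $O(r^{-2}\log r)$.
\end{con}

\end{document}
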